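\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3.5cm]{geometry}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\let\leq\leqslant
\let\geq\geqslant
\let\setminus\smallsetminus
\let\epsilon\varepsilon

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pnt}{pnt}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Local chip games and paintability of bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest paint number of a bipartite graph with maximum degree $\Delta$ is $\Omega(\sqrt{\Delta/\log\Delta})$ and $O(\sqrt{\Delta\log\Delta})$.
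This settles, up to a logarithmic factor, the on-line version of a problem of Alon and Krivelevich (1998).
The same estimates hold for graphs of any fixed chromatic number greater than one, for which the earlier upper bounds were linear in $\Delta$.
Both estimates come from chip games played on the vertices of a graph, with weights designed so that the number of vertices plays no role.
\end{abstract}

\maketitle

\section{Introduction}

This section reviews what is known about list coloring of bipartite graphs of bounded degree and states our theorems.
Section~\ref{sec:chips} reduces on-line list coloring to two chip games, and Section~\ref{sec:main} contains the strategies.
All graphs are finite, and $\Delta\geq 2$ is an integer that bounds the maximum degree.
We write $\log$ for the binary logarithm and $\ln$ for the natural one.
Constants hidden in asymptotic notation are absolute.

\subsection{Paintability}

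Schauz~\cite{Schauz09} and Zhu~\cite{Zhu09} defined the following game on a graph $G=(V,E)$.
In every round Lister \emph{presents} a nonempty set of uncolored vertices, and Painter colors an independent subset of it.
Lister wins as soon as some vertex has been presented $k$ times and is still uncolored.
If Painter can prevent this, then $G$ is \emph{$k$-paintable}.
The least such $k$ is the \emph{paint number} $\pnt(G)$.
It is never smaller than the choice number $\ch(G)$.

For bipartite graphs the dependence on the number of vertices is well understood.
Duraj, Gutowski and Kozik~\cite{DGK16} analyzed a chip game to prove that $\pnt(K_{N,N})=\log N+O(1)$.
The dependence on the maximum degree is much less clear.
Alon and Krivelevich~\cite{AK98} conjectured that bipartite graphs satisfy $\ch(G)=O(\log\Delta)$.
The theorem of Johansson~\cite{Joh96} on triangle-free graphs gives $\ch(G)=O(\Delta/\log\Delta)$, and the constant was improved by Molloy~\cite{Mol19} and, for bipartite graphs, by Bradshaw, Mohar and Stacho~\cite{BMS24}.
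Recently Yu and Yu~\cite{YY26} disproved the conjecture with graphs whose choice number is at least $(\log\Delta)^{2-o(1)}$.

In the on-line setting the gap is wider still.
The upper bounds just mentioned rely on the Local Lemma, which needs all lists in advance.
Orientation methods~\cite{Schauz09,Schauz10} do work on-line, but they give only $\pnt(G)\leq\lceil\Delta/2\rceil+1$.
We know of no published sublinear upper bound, and of no published polynomial lower bound.
Our main result shows that the right exponent is $\frac12$.

\begin{theorem}\label{thm:bipartite}
The largest paint number $p(\Delta)$ of a bipartite graph with maximum degree at most $\Delta$ satisfies
\[
  p(\Delta)=\Omega\bigl(\sqrt{\Delta/\log\Delta}\bigr)
  \qquad\text{and}\qquad
  p(\Delta)=O\bigl(\sqrt{\Delta\log\Delta}\bigr).
\]
\end{theorem}

\subsection{Graphs with bounded chromatic number}

Bradshaw and Zeng~\cite{BZ24} studied the same question for $r$-colorable graphs and proved that $\pnt(G)\leq\bigl(1-\frac{1}{4r+1}\bigr)\Delta+2$.
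Our upper bound applies in this generality, and it needs only a bound on the \emph{fractional chromatic number}.
Recall that this number is at most $r$ if and only if some random independent set contains each vertex with probability exactly $1/r$.

\begin{theorem}\label{thm:general}
If $G$ has maximum degree at most $\Delta$ and fractional chromatic number at most $r$, then
\[
  \pnt(G)=O\bigl(\sqrt{r\Delta\log\Delta}+r\log^2\Delta\bigr).
\]
\end{theorem}

The case $r=2$ is the upper bound in Theorem~\ref{thm:bipartite}.
The bound in Theorem~\ref{thm:general} holds for $\ch(G)$ as well.
For comparison, the off-line result of~\cite{Mol19} for graphs of bounded clique number is of order $\Delta\log\log\Delta/\log\Delta$.
Since bipartite graphs are $r$-colorable for all $r\geq2$, the two theorems have the following consequence.

\begin{corollary}
For every fixed $r\geq 2$, the largest paint number of an $r$-colorable graph with maximum degree at most $\Delta$ is $\Delta^{1/2+o(1)}$.
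\end{corollary}

\section{Chip games}\label{sec:chips}

\subsection{Chips on a graph}

Following Aslam and Dhagat~\cite{AD93}, the authors of~\cite{DGK16} represent an uncolored vertex of $K_{N,N}$ by a chip that advances whenever the vertex is presented.
Pusher moves chips from both parts, and Remover discards those moved in one part.
The weight of a chip doubles with each step.
Pusher plays with groups of chips of equal weight, called bricks, and splits a surviving brick into two.
Remover can discard the heavier side, as in the tenure game of Spencer~\cite{Spencer94}, and then the total weight never grows.

We adapt both ideas to graphs of bounded degree.
For the lower bound, two bricks do not have to be completely joined: a sparse expander between them is enough.
For the upper bound, the difficulty is that the total weight starts at $|V|$, so exponential weights lead to a bound in terms of $\log|V|$.
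Our Remover still compares weights, but he computes them from the positions of all chips and from the structure of the graph.

We use two games.
In both, each vertex of $G$ carries one chip, the position of a chip is a real number, and all chips start at $0$.
Remover \emph{holds} a game at $b$ if he has a strategy under which no chip on the board ever has position greater than $b$.

\subsection{Selection game}

The \emph{$(r,D)$ selection game} has a real parameter $r\geq1$ and an integer parameter $D\geq1$.
In each round Pusher names a set $P\subseteq V$.
Remover \emph{selects} a subset $Y\subseteq P$ and orders it so that every vertex of $Y$ has at most $D$ earlier neighbors in $Y$.
Chips of $P\setminus Y$ advance by $1$, and chips of $Y$ go back by $2r$.
No chip leaves the board in this game.

\subsection{Star game}

In each round of the \emph{$D$-star game} Pusher names a vertex $v$ and a possibly empty set $W$ of its neighbors, all of them still carrying chips.
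Remover has two answers.
\smallskip

\noindent\textbf{Take:} The chip of $v$ leaves the board, and every chip of $W$ advances by $1$.
\smallskip

\noindent\textbf{Skip:} The chip of $v$ advances by $1$, and every chip of $W$ goes back by $\frac{1}{2D}$.

\subsection{Chip games and paintability}

Painter uses the first game to thin out the presented set, and the second one to choose an independent set in what is left.

\begin{proposition}\label{prop:reduction}
If Remover holds the $(r,D)$ selection game on $G$ at $b_1$ and the $D$-star game on $G$ at $b_2$, then $\pnt(G)\leq b_1+(4r+2)b_2+1$.
\end{proposition}

\begin{proof}
Painter keeps one play of each game, acting as Pusher against Remover's strategies.
When Lister presents $P$, Painter names $P$ in the selection game and receives an ordered set $Y$.
He then goes through $Y$ in this order.
If the current vertex $v$ has an earlier neighbor in $Y$ that was taken, he does nothing.
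Otherwise he names, in the star game, the vertex $v$ and the set of its later neighbors in $Y$.
The taken vertices form an independent set, and Painter colors them.

Consider a vertex of $Y$ that remains uncolored.
Either it was skipped or one of its earlier neighbors was taken, so its chip in the star game advanced at least once.
That chip went back at most $D$ times, each time by $\frac1{2D}$.
Hence it gained at least $\frac12$ in this round.
It follows that an uncolored vertex has been selected $s\leq 2b_2$ times.
By the selection game, it has been presented without being selected at most $b_1+2rs$ times.
In total it has been presented at most $b_1+(4r+2)b_2$ times.
\end{proof}

Let $G$ be as in Theorem~\ref{thm:general}.
Propositions~\ref{prop:selection} and~\ref{prop:star} below give $b_1=2\Delta/D$ and $b_2=O(D\log\Delta)$ for every integer $D\geq\ln\Delta$.
Theorem~\ref{thm:general} follows by taking
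\[
  D=\Bigl\lceil\max\Bigl\{\ln\Delta,\ \sqrt{\Delta/(r\ln\Delta)}\Bigr\}\Bigr\rceil .
\]

\section{Main results}\label{sec:main}

\subsection{A strategy for Lister}

We start with the lower bound in Theorem~\ref{thm:bipartite}, which is the shorter part.
Our graph has expanders between sibling blocks of a binary hierarchy, a device similar to the one of Erd\H{o}s, Graham and Szemer\'edi~\cite{EGS75}.

\begin{proposition}\label{prop:lower}
For every $k\geq1$ there is a bipartite graph with maximum degree $O(k^2\log(2k))$ that is not $k$-paintable.
\end{proposition}

\begin{proof}
Put $\epsilon=\frac1{20k}$ and let $D$ be the least integer greater than $\frac2\epsilon\ln\frac{e}{\epsilon}$.
We claim that any two disjoint sets of the same size $m$ can be joined by a bipartite graph of maximum degree at most $D$ in which every two subsets of size at least $\epsilon m$, one on each side, are connected by an edge.
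Take the union of $D$ independent uniformly random perfect matchings, and let $s=\lceil\epsilon m\rceil$.
The expected number of pairs of $s$-sets with no edge between them is at most
\[
  \binom{m}{s}^2\Bigl(1-\frac sm\Bigr)^{sD}\leq\Bigl(\frac e\epsilon\Bigr)^{2s}e^{-\epsilon sD}<1 ,
\]
which proves the claim.

Let the parts $A$ and $B$ be two copies of $\{0,1\}^{16k}$.
For a binary word $\sigma$, the \emph{bricks} $A_\sigma$ and $B_\sigma$ consist of the vertices of $A$ and $B$ with prefix $\sigma$.
For every $\sigma$ of length less than $16k$, join $A_{\sigma0}$ and $B_{\sigma1}$ by a graph from the claim.
The maximum degree is at most $16kD=O(k^2\log(2k))$.

Suppose that Painter has a winning strategy.
The \emph{value} of an uncolored vertex is the number of times it has been presented, and the value of a colored vertex is $-3k$.
All values are then at most $k-1$.
Let $\varphi(\sigma)$ be the current average value on $A_\sigma\cup B_\sigma$, so that $\varphi(\sigma)$ is the mean of $\varphi(\sigma0)$ and $\varphi(\sigma1)$.
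Lister starts with the empty word and extends it letter by letter, maintaining the following.
\smallskip

\noindent\textbf{Value Invariant:} \emph{The current word $\sigma$ satisfies $\varphi(\sigma)\geq|\sigma|/16$.}
\smallskip

\textbf{Case 1.} One of the two extensions of $\sigma$ has average value at least $\varphi(\sigma)+\frac1{16}$.
Lister passes to this extension without presenting anything.
\smallskip

\textbf{Case 2.} Otherwise both extensions have average value greater than $\varphi(\sigma)-\frac1{16}\geq-\frac1{16}$.
If a fraction $\gamma$ of $A_{\sigma i}\cup B_{\sigma i}$ is colored, then $\varphi(\sigma i)\leq k-1-\gamma(4k-1)$, so $\gamma\leq\frac14$.
Thus at least half of $A_{\sigma0}$ and at least half of $B_{\sigma1}$ are uncolored.
Lister presents all uncolored vertices of these two bricks.

Let $m$ be the common size of the two bricks.
Painter colors an independent set, so in one of them, say in $A_{\sigma0}$, he colors fewer than $\epsilon m$ vertices.
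Each of these vertices loses at most $4k$ in value, and each of the other presented vertices gains $1$.
The total value of $A_{\sigma0}\cup B_{\sigma0}$ therefore grows by at least
\[
  \Bigl(\frac12-\epsilon\Bigr)m-4k\epsilon m\geq\frac m4 .
\]
So $\varphi(\sigma0)$ grows by at least $\frac18$, and Lister passes to $\sigma0$.
If the brick with few newly colored vertices is $B_{\sigma1}$, he passes to $\sigma1$ instead.
\smallskip

In both cases the invariant is preserved.
When $\sigma$ reaches length $16k$ we have $\varphi(\sigma)\geq k$, a contradiction.
\end{proof}

For large $\Delta$ we can apply Proposition~\ref{prop:lower} with $k$ equal to a small constant multiple of $\sqrt{\Delta/\log\Delta}$.
This proves the lower bound in Theorem~\ref{thm:bipartite}.

\subsection{Selection game}

For a vector $\mu\in\Real^V$ and a set $S\subseteq V$ we write $\mu(S)=\sum_{v\in S}\mu_v$.

\begin{proposition}\label{prop:selection}
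If $G$ has maximum degree at most $\Delta$ and fractional chromatic number at most $r$, then Remover holds the $(r,D)$ selection game on $G$ at $2\Delta/D$.
\end{proposition}

\begin{proof}
Let $d\in\Real^V$ be the vector of positions, and let $A$ be the adjacency matrix of $G$.
\smallskip

\noindent\textbf{Matrix Invariant:} \emph{The matrix $M=\frac2D(\Delta I-A)-\diag(d)$ is positive semidefinite.}
\smallskip

This holds at the start, as the eigenvalues of $A$ are at most $\Delta$.
The diagonal of $M$ shows that the invariant implies $d_v\leq2\Delta/D$ for all $v$.
It remains to preserve it in one round.

By the Perron--Frobenius theorem, applied to each component of $G$, there is a vector $\psi$ with positive entries such that $M\psi\geq0$ coordinatewise.
Every $x\in\Real^V$ can be written as $x_v=\psi_vz_v$.
Expanding both sides verifies the standard ground state identity
\begin{equation}\label{eq:ground}
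  x^{T}Mx=\sum_{v\in V}\psi_v(M\psi)_vz_v^2+\frac2D\sum_{uv\in E}\psi_u\psi_v(z_u-z_v)^2 .
\end{equation}
Give a vertex $v$ weight $\mu_v=\psi_v^2$, and an edge $uv$ cost $\kappa_{uv}=\min\{\mu_u,\mu_v\}/D$.
Note that $\kappa_{uv}\leq\psi_u\psi_v/D$.
For disjoint sets $X$ and $Z$, let $\kappa(X,Z)$ be the total cost of the edges between them.
When Pusher names $P$, Remover selects a set $Y\subseteq P$ that maximizes
\[
  F(Y)=\mu(Y)-\sum_{uv\in E(G[Y])}\kappa_{uv}.
\]
Deleting a vertex from $Y$ does not increase $F$, so
\begin{equation}\label{eq:single}
  \kappa(\{v\},Y\setminus\{v\})\leq\mu_v\qquad\text{for all }v\in Y.
\end{equation}
In particular, $v$ has at most $D$ neighbors in $Y$ of weight at least $\mu_v$.
Ordering $Y$ by nonincreasing weight thus gives a legal answer.

Let $Q$ be a random independent set containing each vertex with probability $1/r$, and let $S\subseteq P$.
Comparing $Y$ with $(Y\setminus S)\cup(Q\cap S)$, we get
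\[
  F(Y\setminus S)+\mu(Q\cap S)-\kappa(Q\cap S,Y\setminus S)\leq F(Y)\leq F(Y\setminus S)+\mu(S\cap Y).
\]
Taking expectations gives $\mu(S)-\kappa(S,Y\setminus S)\leq r\mu(S\cap Y)$.
By~\eqref{eq:single} we have $\kappa(S\cap Y,Y\setminus S)\leq\mu(S\cap Y)$, and therefore
\begin{equation}\label{eq:cut}
  \mu(S\setminus Y)\leq r\mu(S\cap Y)+\kappa(S\setminus Y,Y\setminus S).
\end{equation}

Now fix $z\in\Real^V$.
We apply~\eqref{eq:cut} to the sets
\[
  S_t=\{w\in P\setminus Y: z_w^2>t\}\cup\{v\in Y: 2z_v^2>t\}
\]
and integrate over $t>0$.
An edge $wv$ with $w\in P\setminus Y$ and $v\in Y$ contributes to the last term of~\eqref{eq:cut} only for $2z_v^2\leq t<z_w^2$.
This interval has length at most $2(z_w-z_v)^2$.
Hence
\[
  \sum_{w\in P\setminus Y}\mu_wz_w^2-2r\sum_{v\in Y}\mu_vz_v^2\leq2\sum_{uv\in E}\kappa_{uv}(z_u-z_v)^2 .
\]
The left side is exactly the amount by which $x^TMx$ drops in this round.
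By~\eqref{eq:ground}, the right side is at most the old value of $x^TMx$.
So the new matrix is positive semidefinite.
\end{proof}

\subsection{Weights for the star game}

It is well known in on-line learning (see~\cite{CBL06}) that exponential weights are the maximizer of a linear function plus entropy.
Entropy ranges up to $\log|V|$.
We construct a substitute with range $O(\log\Delta)$, which has to be strictly concave only along the edges of $G$.

Let $\Omega$ be the set of nonnegative vectors in $\Real^V$, and let $\norm{\mu}=\mu(V)$.
For a function $f:\Omega\to\Real$ and $a,b\in\Omega$ put
\[
  \partial f(a,b)=f(a+b)-f(a)-f(b).
\]
We call $f$ \emph{admissible} if it is continuous, $f(t\mu)=tf(\mu)$ for all $t\geq0$, and $\partial f\geq0$ everywhere.
Admissible functions are concave.
A pair $(a,b)$ \emph{splits} an edge if its ends can be named $u$ and $v$ so that $a_u\geq b_u$ and $3a_v\leq b_v$.

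We need three classical facts.
The function $\ln\det$ is concave on positive definite Hermitian matrices.
For a positive definite matrix $B$, the logarithm of the principal minor $\det B[S]$ is a submodular function of $S$, with the empty minor equal to $1$.
Both can be found in~\cite{HJ13}.
Finally, if $\ell$ is a submodular set function with $\ell(\emptyset)=0$, then
$\mu\mapsto\int_0^\infty\ell(\{v:\mu_v>t\})\,dt$
is convex and positively homogeneous on $\Omega$, and hence subadditive~\cite{Lov83}.
Our use of determinants was suggested by the theorem of Kiefer and Wolfowitz on optimal designs~\cite{KW60}.

\begin{proposition}\label{prop:edge}
There is an absolute constant $c>0$ with the following property.
For every graph of maximum degree at most $\Delta$ there is an admissible function $g$ such that $|g(\mu)|\leq2\norm{\mu}\ln\Delta$ for all $\mu\in\Omega$, and
\[
  \partial g(a,b)\geq c\min\{a_u+b_u,\ a_v+b_v\}
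\]
whenever $(a,b)$ splits an edge $uv$.
\end{proposition}

\begin{proof}
Let $\Lambda=2\ln\Delta>1$.
Let $\mathcal K$ be the compact convex set of real positive semidefinite matrices indexed by $V$ with all diagonal entries equal to $1$.
For $K\in\mathcal K$, $S\subseteq V$ and $\mu\in\Omega$ define $\ell(K,S)=\ln\det(I+K)[S]$ and
\begin{align*}
  T(K,\mu)&=\sum_{xy\in E}\Delta^{1-2K_{xy}}\sqrt{\mu_x\mu_y},\\
  N(K,\mu)&=\int_0^\infty\ell\bigl(K,\{x:\mu_x>t\}\bigr)\,dt,\\
  g(\mu)&=\min_{K\in\mathcal K}\bigl(T(K,\mu)-\Lambda N(K,\mu)\bigr).
\end{align*}
The function $g$ is continuous and positively homogeneous.
Hadamard's inequality gives $0\leq\ell(K,S)\leq|S|\ln2$, so $0\leq N(K,\mu)\leq\norm\mu$.
We always have $T\geq0$, and for the all-ones matrix $K$ we have $T(K,\mu)\leq\norm\mu/2$.
Thus $|g(\mu)|\leq\Lambda\norm\mu$.

Fix $a,b\in\Omega$, put $\mu=a+b$, and let $K$ attain the minimum for $\mu$.
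Choose angles $\theta_x\in[0,\frac\pi2]$ with $a_x=\mu_x\sin^2\theta_x$, and write $\gamma_{xy}=\cos(\theta_x-\theta_y)$.
Let $U$ be the diagonal matrix with entries $e^{i\theta_x}$.
With $\epsilon=\frac1{2\Lambda}$, set
\[
  L=\tfrac12(UKU^*+U^*KU),\qquad K'=(1-\epsilon)K+\epsilon L .
\]
We have $L_{xy}=\gamma_{xy}K_{xy}$, so both $L$ and $K'$ belong to $\mathcal K$.
We use $K'$ as a candidate for both $g(a)$ and $g(b)$.
Since $N(K',\cdot)$ is subadditive,
\begin{equation}\label{eq:two}
  \partial g(a,b)\geq\bigl(T(K,\mu)-T(K',a)-T(K',b)\bigr)+\Lambda\bigl(N(K',\mu)-N(K,\mu)\bigr).
\end{equation}

Consider the first bracket.
For an edge $xy$ we have
\[
  \sqrt{a_xa_y}+\sqrt{b_xb_y}=\gamma_{xy}\sqrt{\mu_x\mu_y}\leq e^{-(1-\gamma_{xy})}\sqrt{\mu_x\mu_y}.
\]
Moreover $K'_{xy}\geq K_{xy}-\epsilon(1-\gamma_{xy})$, so $\Delta^{1-2K'_{xy}}\leq\Delta^{1-2K_{xy}}e^{(1-\gamma_{xy})/2}$.
Hence the edge $xy$ contributes to the first bracket at least
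\begin{equation}\label{eq:first}
  \bigl(1-e^{-(1-\gamma_{xy})/2}\bigr)\Delta^{1-2K_{xy}}\sqrt{\mu_x\mu_y}\geq0 .
\end{equation}

Consider the second bracket.
For a set $S$ let $H_1=(I+UKU^*)[S]$ and $H_2=(I+U^*KU)[S]$.
Both matrices are positive definite, both have the same determinant as $(I+K)[S]$, and their mean is $(I+L)[S]$.
If $\lambda_1,\lambda_2,\ldots$ are the eigenvalues of $H_1^{-1}H_2$, which are positive, then
\begin{equation}\label{eq:second}
  \ell(L,S)-\ell(K,S)=\sum_j\ln\frac{1+\lambda_j}{2\sqrt{\lambda_j}},
\end{equation}
and each term of the sum is nonnegative.
By concavity of $\ln\det$,
\begin{equation}\label{eq:mix}
  \ell(K',S)-\ell(K,S)\geq\epsilon\bigl(\ell(L,S)-\ell(K,S)\bigr)\geq0 .
\end{equation}
So both brackets in~\eqref{eq:two} are nonnegative, and $g$ is admissible.

Now suppose that $(a,b)$ splits $uv$.
We may assume that $\mu_u,\mu_v>0$.
Then one of the angles $\theta_u,\theta_v$ is at least $\frac\pi4$ and the other is at most $\frac\pi6$.
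Their difference $\delta=|\theta_u-\theta_v|$ lies in $[\frac\pi{12},\frac\pi2]$.
\smallskip

\textbf{Case 1.} $K_{uv}<\frac12$.
Then $\Delta^{1-2K_{uv}}\geq1$.
By~\eqref{eq:first}, the first bracket is at least $c_1\min\{\mu_u,\mu_v\}$, where $c_1=1-e^{-(1-\cos(\pi/12))/2}>0$.
\smallskip

\textbf{Case 2.} $K_{uv}\geq\frac12$.
Let $S$ contain $u$ and $v$.
Let $w\in\mathbb C^S$ have entries $w_u=e^{i\theta_u}$ and $w_v=-e^{i\theta_v}$, and zeros elsewhere.
Then
\[
  \frac{w^*H_2w}{w^*H_1w}=\frac{4-2K_{uv}\cos2\delta}{4-2K_{uv}}\geq1+\frac{1-\cos(\pi/6)}{3}>1.04 .
\]
So some $\lambda_j$ exceeds $1.04$, and the sum in~\eqref{eq:second} is at least $c_2=\ln\frac{2.04}{2\sqrt{1.04}}>0$.
This applies to the set $S=\{x:\mu_x>t\}$ for every $t<\min\{\mu_u,\mu_v\}$.
By~\eqref{eq:mix} and $\Lambda\epsilon=\frac12$, the second summand in~\eqref{eq:two} is at least $\frac{c_2}2\min\{\mu_u,\mu_v\}$.
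\smallskip

The proposition follows with $c=\min\{c_1,c_2/2\}$.
\end{proof}

Proposition~\ref{prop:edge} gains from one split edge at a time.
To handle a star with many light leaves we rescale the coordinates at random, so that one leaf is likely to represent all of them.
This resembles priority sampling~\cite{DLT07}.

\begin{proposition}\label{prop:weights}
Let $G$ have maximum degree at most $\Delta$, and let $D\geq\ln\Delta$ be an integer.
There are a number $R=O(\log\Delta)$ and an admissible function $h$ with $0\leq h(\mu)\leq R\norm\mu$ such that:
\begin{enumerate}
\item[(i)] if $W$ is a set of neighbors of $v$ and $(a,b)$ splits $vw$ for every $w\in W$, then
\[
  \partial h(a,b)\geq\min\Bigl\{a_v+b_v,\ \frac{a(W)+b(W)}{D}\Bigr\};
\]
\item[(ii)] for every $d\in\Real^V$, every maximizer of $\ip\mu d+h(\mu)$ on $\{\mu\in\Omega:\norm\mu=1\}$ has only positive entries.
\end{enumerate}
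\end{proposition}

\begin{proof}
Let $\xi_x$, for $x\in V$, be independent random variables with values in $[1,\Delta]$ such that $\Pr[\xi_x\geq t]=\frac1{Dt}$ for $1<t\leq\Delta$.
Then $\Ex\,\xi_x=1+\frac{\ln\Delta}D\leq2$.
Write $\xi\mu$ for the coordinatewise product.
With $g$ and $c$ from Proposition~\ref{prop:edge}, define
\[
  q(\mu)=\frac1{|V|}\Bigl(\sum_{x\in V}\sqrt{\mu_x}\Bigr)^2,
  \qquad
  h(\mu)=\frac4c\bigl(\Ex\,g(\xi\mu)+4\norm\mu\ln\Delta\bigr)+q(\mu).
\]
By the Cauchy--Schwarz inequality, $q$ is admissible and $0\leq q(\mu)\leq\norm\mu$.
Also $|\Ex\,g(\xi\mu)|\leq4\norm\mu\ln\Delta$.
So $h$ is admissible, and the required bounds hold with $R=1+\frac{32}c\ln\Delta$.

To prove (i), let $\mu=a+b$ and $m=\mu(W)$.
We may assume that $m>0$.
We claim that with probability at least $\frac12$ some $w\in W$ has $\xi_w\mu_w\geq\frac m{2D}$.
This is certain if some $\mu_w$ is at least $\frac m{2D}$, so assume otherwise.
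As $|W|\leq\Delta$, the vertices $w\in W$ with $\mu_w\geq\frac m{2\Delta}$ have total weight at least $\frac m2$.
For each of them the number $\frac m{2D\mu_w}$ lies in $(1,\Delta]$, so $\xi_w\mu_w\geq\frac m{2D}$ has probability $2\mu_w/m$.
These events are independent and their probabilities sum to at least $1$.
One of them occurs with probability at least $1-\frac1e$, which proves the claim.
The pair $(\xi a,\xi b)$ splits the same edges as $(a,b)$, and $\xi_v\geq1$.
Hence
\[
  \partial h(a,b)\geq\frac4c\,\Ex\,\partial g(\xi a,\xi b)\geq2\min\Bigl\{\mu_v,\frac m{2D}\Bigr\}\geq\min\Bigl\{\mu_v,\frac mD\Bigr\}.
\]

To prove (ii), suppose that $\norm\mu=1$ and $\mu_x=0$.
Replace $\mu$ by $(1-t)\mu+te_x$, where $e_x$ is the unit vector of $x$.
The new value of $q$ is at least $(1-t)q(\mu)+2\sqrt{t(1-t)}/|V|$.
The rest of the maximized function is concave, so it drops by at most a multiple of $t$.
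For small $t>0$ the total increases, so $\mu$ is not a maximizer.
\end{proof}

\subsection{Star game}

With these weights Remover again follows a simple rule.
He takes the center of the star unless its leaves are much heavier.

\begin{proposition}\label{prop:star}
If $G$ has maximum degree at most $\Delta$ and $D\geq\ln\Delta$ is an integer, then Remover holds the $D$-star game on $G$ at $O(D\log\Delta)$.
\end{proposition}

\begin{proof}
Take $h$ and $R$ from Proposition~\ref{prop:weights}, and let $\alpha=\frac1{72D}$.
Remover keeps a vector $d\in\Real^V$.
As long as the chip of $v$ is on the board, $d_v$ is $\alpha$ times its position.
When this chip is taken, $d_v$ decreases by $1$, and it never changes again.
\smallskip

\noindent\textbf{Weight Invariant:} \emph{Every $\nu\in\Omega$ satisfies $\ip\nu d+h(\nu)\leq R\norm\nu$.}
\smallskip

This holds for $d=0$.
For $\nu=e_v$ it gives $d_v\leq R$, so no chip gets beyond position $72DR$.
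It remains to preserve the invariant in one round.

Let $\mu$ maximize $\ip\mu d+h(\mu)$ over $\mu\in\Omega$ with $\norm\mu=1$, and let $\lambda\leq R$ be the maximum.
All entries of $\mu$ are positive.
For $\nu\in\Omega$ and $s\geq0$, homogeneity gives
\[
  \ip{\nu+s\mu}d+h(\nu+s\mu)\leq\lambda(\norm\nu+s)
  \qquad\text{and}\qquad
  \ip{s\mu}d+h(s\mu)=\lambda s .
\]
Subtracting, we obtain
\[
  \ip\nu d+h(\nu)+\partial h(\nu,s\mu)\leq R\norm\nu .
\]
So a change of $d$ to $d+\delta$ preserves the invariant provided that for every $\nu\in\Omega$ there is an $s\geq0$ with
\begin{equation}\label{eq:goal}
  \ip\nu\delta\leq\partial h(\nu,s\mu).
\end{equation}
This condition is automatic when $\ip\nu\delta\leq0$.
Suppose that Pusher names $v$ and $W$, and fix $\nu\in\Omega$.
\smallskip

\textbf{Case 1.} $\mu(W)\leq12D\mu_v$.
Remover takes $v$, so $\ip\nu\delta=\alpha\nu(W)-\nu_v$.
We may assume that this is positive.
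Put $s=\frac{\nu(W)}{2\mu(W)}$.
Then
\[
  s\mu_v\geq\frac{\nu(W)}{24D}=3\alpha\nu(W)>3\nu_v .
\]
Let $W'=\{w\in W:\nu_w\geq s\mu_w\}$.
The pair $(\nu,s\mu)$ splits $vw$ for every $w\in W'$.
Since $\nu(W\setminus W')\leq s\mu(W)=\nu(W)/2$, we have $\nu(W')\geq\nu(W)/2$.
Proposition~\ref{prop:weights}(i) gives
\[
  \partial h(\nu,s\mu)\geq\min\Bigl\{s\mu_v,\frac{\nu(W)}{2D}\Bigr\}\geq\alpha\nu(W),
\]
which implies~\eqref{eq:goal}.
\smallskip

\textbf{Case 2.} $\mu(W)>12D\mu_v$.
Remover skips $v$, so $\ip\nu\delta=\alpha\bigl(\nu_v-\frac{\nu(W)}{2D}\bigr)$.
Put $s=\nu_v/\mu_v$ and $W'=\{w\in W:3\nu_w\leq s\mu_w\}$.
If $\mu(W')<\mu(W)/2$, then
\[
  \nu(W)\geq\frac s3\cdot\frac{\mu(W)}2\geq2Ds\mu_v=2D\nu_v ,
\]
and $\ip\nu\delta\leq0$.
Otherwise $\mu(W')\geq6D\mu_v$.
The pair $(\nu,s\mu)$ splits $vw$ for every $w\in W'$, so
\[
  \partial h(\nu,s\mu)\geq\min\Bigl\{s\mu_v,\frac{s\mu(W')}D\Bigr\}=\nu_v\geq\ip\nu\delta .
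\]

Thus~\eqref{eq:goal} holds in both cases, and Remover holds the game at $72DR$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:bipartite} and~\ref{thm:general}.
A factor of order $\log\Delta$ remains between the two bounds in Theorem~\ref{thm:bipartite}, and we do not know the exact order of $p(\Delta)$.
The graph in Proposition~\ref{prop:lower} is a subgraph of $K_{N,N}$ with $N=2^{16k}$, so by~\cite{DGK16} its paint number is $\Theta(k)$.
A better lower bound would therefore need a different graph.
We also leave open whether the dependence on $r$ in Theorem~\ref{thm:general} is optimal when $r$ grows with $\Delta$.

\end{document}
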